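\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Ancient solutions to the $\alpha$-Gauss curvature flow]{Classification of convex ancient solutions to flows by powers of the Gauss curvature}
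\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the convex ancient solutions to the flow by the $\alpha$-th power of the Gauss curvature in $\R^{n+1}$, for all $n\ge1$ and $\alpha>\frac12$. A non-compact solution is stationary or a translating soliton. A compact solution sweeps out a cylinder $\Omega\times\R^m$ with $\Omega$ bounded and convex, and each such cylinder is swept out by exactly one compact solution up to translations. In particular, only spheres sweep out the whole space. The range $\alpha>\frac12$ is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\alpha>0$. A family $\Sigma_t=F(M^n,t)$ of complete convex hypersurfaces in $\R^{n+1}$ solves the {\em $\alpha$-Gauss curvature flow} ($\alpha$-GCF) if
\begin{equation}
\tfrac{\p}{\p t}F=-K^\alpha\nu,
\end{equation}
where $K$ is the Gauss curvature and $\nu$ is the outer unit normal. We write $\hat\Sigma_t$ for the closed convex set bounded by $\Sigma_t$.

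The case $\alpha=1$ is W. Firey's model of worn stones \cite{Fi}. K. Tso \cite{Ts} for $\alpha=1$, and B. Chow \cite{Ch85} for all $\alpha$, proved that a smooth closed strictly convex hypersurface contracts to a point. For $\alpha>\frac1{n+2}$ the point is round. This follows from the convergence to a shrinking soliton \cite{GN,AGN} and the uniqueness of such solitons \cite{An03,BCD}.

\smallskip
Our subject is the {\em ancient solutions}, those defined on an interval $(-\infty,T)$. The simplest are the shrinking spheres, the stationary convex sets which contain a line, and the translating solitons. For $\alpha>\frac12$, J. Urbas \cite{Ur1,Ur2} showed that on each bounded convex domain $\Omega\subset\R^n$ the problem
\begin{equation}\label{eq-soliton}
\det D^2u=\lambda^{1/\alpha}(1+|Du|^2)^{\frac{n+2}2-\frac1{2\alpha}},\qquad |\R^n\setminus Du(\Omega)|=0,
\end{equation}
has a convex Alexandrov solution $u_\Omega$, unique up to an additive constant. The speed $\lambda$ is determined by $|\Omega|$, and the soliton is $\p\{x_{n+1}>u_\Omega(x)+\lambda t\}$.

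For curves and $\alpha=1$, the convex ancient solutions were classified by P. Daskalopoulos, R. Hamilton and N. Sesum \cite{DHS} and by T. Bourni, M. Langford and G. Tinaglia \cite{BLT}; see also X.-J. Wang \cite{Wa}. For $\alpha>\frac12$, S. Chen \cite{Che} proved that a compact ancient curve is a circle or lies in a strip. Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{B6} constructed a solution in a strip for $\frac12<\alpha<1$ and treated non-compact curves in that range. They proved uniqueness in the strip for $\frac23<\alpha<1$.

In higher dimensions, B. Choi, K. Choi and P. Daskalopoulos \cite{CCD} considered $\alpha=1$ and solutions asymptotic to $\Omega\times\R$ with $\Omega$ bounded. They showed that the soliton is the only non-compact one and that, if $\p\Omega$ is $C^{1,1}$, there is exactly one compact one. B. Choi, K. Choi and D. Noh \cite{CCN} constructed rotationally symmetric examples in $\R^3$, in a slab for $\alpha=1$ and in a round cylinder for $\alpha>\frac12$. Very recently, X.-J. Wang and R. Zhu \cite{WZ} classified all {\em compact} convex ancient solutions for $\alpha=1$.

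\smallskip
The arguments of \cite{CCD,WZ} rest on the fact that, for $\alpha=1$, the enclosed volume decreases at a constant rate. The uniqueness proof in \cite{B6} needs the area under the soliton to be finite, which fails for $\alpha\le\frac23$. We use neither property, and obtain the classification for every $\alpha>\frac12$, compact or not. Since flat sides occur, solutions are understood in the weak sense of Definition \ref{def-weak}, which includes the classical ones.

\begin{definition}[Asymptotic cylinder]
An ancient solution {\em sweeps out} the set $\cU=\bigcup_t\Int\hat\Sigma_t$. If $\cU=\Omega\times\R^m$, where $1\le m\le n+1$ and $\Omega\subset\R^{n+1-m}$ is a bounded convex domain, we call $\cU$ its {\em asymptotic cylinder}. For $m=n+1$ this means $\cU=\R^{n+1}$.
\end{definition}

Our first result concerns non-compact solutions, with no restriction on $\cU$.

\begin{theorem}[Non-compact ancient solutions]\label{thm-noncompact}
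Let $\alpha>\frac12$ and let $\Sigma_t$ be a non-compact convex ancient solution to the $\alpha$-GCF. Either $\hat\Sigma_t$ contains a line and is stationary, or, after a rigid motion, $\Sigma_t$ is the translating soliton over a bounded convex domain $\Omega\subset\R^n$.
\end{theorem}

The next two results give the complete list of compact solutions.

\begin{theorem}[Existence of ancient ovals]\label{thm-existence}
Let $\alpha>\frac12$ and $1\le m\le n+1$. For every bounded convex domain $\Omega\subset\R^{n+1-m}$ there is a compact, $O(m)$-invariant, convex ancient solution $\Gamma^\Omega_t$, $t<0$, which becomes extinct at $t=0$ and has asymptotic cylinder $\Omega\times\R^m$.
\end{theorem}

\begin{theorem}[Uniqueness of compact ancient solutions]\label{thm-compact}
Let $\alpha>\frac12$ and let $\Sigma_t$ be a compact convex ancient solution to the $\alpha$-GCF which becomes extinct at $t=0$. After a rotation, it has an asymptotic cylinder $\Omega\times\R^m$, and $\Sigma_t=\Gamma^\Omega_t+\xi$ for some $\xi\in\{0\}\times\R^m$. In particular, if it sweeps out $\R^{n+1}$, it is a shrinking sphere.
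\end{theorem}

Both theorems fail for every smaller power.

\begin{theorem}[Sharpness of the range]\label{thm-sharp}
Let $0<\alpha\le\frac12$. No compact convex ancient solution lies in a cylinder $\Omega\times\R$ with $\Omega$ bounded. Moreover, there is a compact convex ancient solution which sweeps out $\R^{n+1}$ and is not a sphere.
\end{theorem}

\begin{remark}
For $\alpha=1$, Theorems \ref{thm-existence} and \ref{thm-compact} are the result of \cite{WZ}. For $\alpha\neq1$, Theorem \ref{thm-compact} appears to be new for all $n\ge2$, and for curves when $\frac12<\alpha\le\frac23$ or $\alpha>1$. Theorem \ref{thm-noncompact} removes the cylinder hypothesis of \cite{CCD} already for $\alpha=1$. Some cases of Theorem \ref{thm-sharp} are known: ellipsoids for $\alpha=\frac1{n+2}$, and the curves of \cite{CS} for small $\alpha$. We do not classify the solutions for $\alpha\le\frac12$.
\end{remark}

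The paper is organized as follows. Section \ref{sec-prelim} introduces weak solutions and two tools, a volume estimate and a maximum principle of Alexandrov--Bakelman--Pucci type. Section \ref{sec-asymp} describes a compact solution as $t\to-\infty$. Its plan (a degenerate blow-down, an extremal cone, and Alexandrov reflection \cite{CG}) is that of \cite[Section 2]{WZ}. There the reflection is started by a localization argument and propagated by the volume identity; here our maximum principle does both.

Theorem \ref{thm-noncompact} is proved in Section \ref{sec-noncompact}, by comparing the speeds at $t=\pm\infty$ as in \cite{CCD}. Sections \ref{sec-existence}, \ref{sec-unique} and \ref{sec-sharp} contain the proofs of Theorems \ref{thm-existence}, \ref{thm-compact} and \ref{thm-sharp}.

\section{Preliminaries}\label{sec-prelim}

We set $N=n+1$ and $p=1/\alpha$, and let $\sigma$ be the area measure of $S^n$. Except in Section \ref{sec-sharp} we assume $p<2$. We write $x=(x',x'')\in\R^k\times\R^m$, $k+m=N$, and $\theta=\nu''/|\nu''|\in S^{m-1}$ for a unit vector $\nu$ with $\nu''\ne0$. On $S^0$ we use the counting measure and the Laplacian is zero. If $k=0$, then $|\Omega|=1$. The symbol $\approx$ means comparable up to positive constants.

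A {\em body} is a compact convex set with non-empty interior. It is {\em smooth} if its boundary is smooth with positive curvature. The flow $\Phi_t(Q)$ of a smooth body exists until it shrinks to a point \cite{Ts,Ch85}. It preserves inclusions, and $\Phi_t(\lambda Q)=\lambda\Phi_{t/\lambda^{1+n\alpha}}(Q)$. Its support function $h$ and its speed $v=-\p_th$ satisfy
\[
v^p\det r=1,\qquad\text{where } r=r[h],\quad r[w]:=\nabla^2w+wI .
\]
In the coordinates $(\nu,t)$, the volume element of $Q$ is $v\det r\,d\sigma\,dt$.

\begin{definition}\label{def-weak}
For a closed convex set $Q\ne\R^N$ with non-empty interior, $\Phi_t(Q)$ is the closure of the union of $\Phi_t(Q')$ over all smooth bodies $Q'\subset Q$. A family $\hat\Sigma_t$ of such sets is a {\em weak solution} if $\hat\Sigma_t=\Phi_{t-t_0}(\hat\Sigma_{t_0})$ whenever $t_0\le t$. The {\em arrival time} is $t_Q(x)=\sup\{t:x\in\Phi_t(Q)\}$ and the {\em lifetime} is $T_Q=\sup t_Q$.
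\end{definition}

For bodies this is the viscosity solution of \cite[Theorem 15]{An00}, and for the sets considered in \cite{CCD} it is the weak solution used there. Classical solutions are weak solutions; see Remark \ref{rem-classical}. Comparison with slightly dilated bodies shows that $T_Q$, $t_Q$ and $\Phi_t(Q)$, $t<T_Q$, depend continuously on the body $Q$.

\begin{theorem}[B. Chow \cite{Ch91}]\label{thm-harnack}
For all $\alpha>0$ and every smooth body, $t^{n\alpha/(1+n\alpha)}v(\nu,t)$ is non-decreasing in $t$.
\end{theorem}

Equivalently, $h$ is concave in $t^{1/(1+n\alpha)}$. Hence $t_Q^{1/(1+n\alpha)}$ is concave for every body $Q$. Letting the initial time tend to $-\infty$, we see that the set $\{(x,t):x\in\hat\Sigma_t\}$ is convex for every ancient solution.

The following lemma takes the place of the volume identity.

\begin{lemma}\label{lem-volume}
There are $C$ and $\gamma_0\in(0,1]$, depending on $n,\alpha$, such that the following hold for every body $Q$ of diameter $\cD$ and lifetime $T$.
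\begin{enumerate}[{\em (i)}]
\item $C^{-1}T^p\cD^{1-p}\le|Q|\le CT^p\cD^{1-p}$.
\item If $E\subset S^n$ is open, the set where $-Dt_Q/|Dt_Q|\in E$ has volume at most $C\sigma(E)^{\gamma_0}|Q|$.
\item If $Q$ is smooth and $\delta T\le t\le(1-\delta)T$, then $\hat v=Tv/\cD$ satisfies
\[
\hat v\le C_\delta,\qquad\int_E\hat v^{1-p}d\sigma\le C_\delta\,\sigma(E)^{\gamma_0},\qquad\sigma\{\hat v\le\e\}\le C\e^{p/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be smooth. Let $e$ be the direction of a diameter and $P$ the measure of the projection of $Q$ along $e$, so that $|Q|\le\cD P\le N|Q|$. The concavity of $h$ in $t^{1/(1+n\alpha)}$ and Cauchy's projection formula give
\begin{equation}\label{eq-cauchy}
v\le\frac{\cD T}{t(T-t)},\qquad\int_{S^n}|\nu\cdot e|\,v^{-p}d\sigma\le2P .
\end{equation}
At $t=T/2$ these yield $P\ge c(T/\cD)^p$, which is the lower bound in (i).

The volume element is $v^{1-p}d\sigma dt$. If $p\le1$, the first inequality gives $\int_0^T\!\int_Ev^{1-p}\le C\sigma(E)T^p\cD^{1-p}$. If $1<p<2$, H\"older's inequality gives
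\[
\int_Ev^{1-p}d\sigma\le(2P)^{1-\alpha}\Big(\int_E|\nu\cdot e|^{1-p}d\sigma\Big)^\alpha\le CP^{1-\alpha}\sigma(E)^{2\alpha-1}.
\]
With $E=S^n$ this shows $\cD P\le CTP^{1-\alpha}$, that is, $P\le C(T/\cD)^p$. In both cases we obtain (i), (ii) and the first two bounds in (iii). Now $\int|\nu\cdot e|\hat v^{-p}\le C$, and the third bound follows from Chebyshev's inequality on $\{|\nu\cdot e|\ge\e^{p/2}\}$.

For a general body, approximate. The gradients of the concave functions $t_Q^{1/(1+n\alpha)}$ converge almost everywhere. The limit is non-zero almost everywhere, since the maximum set of $t_Q$ contains no ball. Thus (ii) follows from Fatou's lemma.
\end{proof}

As a consequence, the arrival time of a thin body hardly depends on the short variables.

\begin{lemma}\label{lem-thin}
There are $\gamma_1,\rho_0>0$, depending on $n,\alpha$, with the following property. Let $\rho\ge\rho_0$, $\eta=\rho^{-\gamma_1}$ and $\eta(B^k_1\times B^m_\rho)\subset Q\subset\eta^{-1}(B^k_1\times B^m_\rho)$. Then
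\[
|t_Q(x)-t_Q(y)|\le\eta T_Q\qquad\text{for } x,y\in(1-\eta)Q\text{ with }x''=y''.
\]
\end{lemma}

\begin{proof}
We use the coordinates $(x',x''/\rho)$. The function $u=(t_Q/T_Q)^{1/(1+n\alpha)}$ is concave with values in $[0,1]$. On the $\frac12\eta^2$-neighborhood $W$ of $(1-\eta)Q$ we therefore have $|Du|\le2\eta^{-2}$. Where the normal in the original coordinates satisfies $|\nu''|\ge\rho^{-1/2}$, we have $|D'u|\le\rho^{-1/2}|Du|$. By Lemma \ref{lem-volume}(ii), the remaining points have volume at most $C\rho^{-\gamma_0/2}\eta^{-N}$. Hence $\int_W|D'u|\le C\eta^{-N-2}\rho^{-\gamma_0/2}$.

Averaging over the translates of the segment $[x,y]$ by vectors of length at most $\eta^4$, we find
\[
|u(x)-u(y)|\le4\eta^2+C\eta^{-5N-3}\rho^{-\gamma_0/2}.
\]
With $\gamma_1=\gamma_0/(10N+10)$ this is at most $C\eta^2$, which suffices.
\end{proof}

A compact ancient solution will be written as $Q_s$, $s>0$, where $s$ is the remaining lifetime. Its support function $h(\nu,s)$ is concave in $s$, and $U(x)=\inf\{s:x\in Q_s\}$ is convex. We put $\cD(s)=\diam Q_s$. Flowing a smooth approximation of $Q_S$ with $S$ very large, we obtain smooth solutions which are as close to $Q_s$ as we wish on a given compact interval. By Theorem \ref{thm-harnack}, their speed $v=\p_sh$ satisfies $\p_sv\le\delta v$ with $\delta$ as small as we wish.

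Let $s_j\to\infty$ and $\rho_j\approx\cD(s_j)$. By {\em smooth approximations} of $\rho_j^{-1}Q_{s_js}$ we mean families $Q^j_s$ obtained in this way, on intervals exhausting $(0,\infty)$. They satisfy
\begin{equation}\label{eq-approx}
v_j^p\det r_j=c_j:=s_j^p\rho_j^{-n-p},\qquad\p_sv_j\le o(1)v_j .
\end{equation}
Their volume element is $d\mu_j=c_jv_j^{1-p}d\sigma ds$, and $c_j\approx|Q^j_1|$ by Lemma \ref{lem-volume}(i). By part (iii), on compact intervals of $s$,
\begin{equation}\label{eq-ui}
v_j\le C,\qquad\int_Ev_j^{1-p}d\sigma\le C\sigma(E)^{\gamma_0},\qquad\sigma\{v_j\le\e\}\le C\e^{p/2}.
\end{equation}
Thus $\mu_j/c_j$ and $d\sigma ds$ are absolutely continuous with respect to each other, uniformly in $j$.

We finish with the linearized equation. Let $h$ be a smooth solution of $v^p\det r=c$ for $s_0\le s\le s_1$, with $v=\p_sh$. Define
\begin{equation}\label{eq-L}
\cL f=\frac{\p_s(vf)}v+\alpha\tr\big(r^{-1}r[vf]\big)=\p_sf+\alpha v^{p-1}\operatorname{div}\big(v^{2-p}r^{-1}\nabla f\big).
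\end{equation}
The two forms agree because $\cL1=0$, as one sees by differentiating the equation, and because the cofactor matrix of $r$ is divergence free. The operator $\cL$ is parabolic in the direction of decreasing $s$. We have $\cL s=1$ and $\cL(h/v)=1+n\alpha$, so that
\begin{equation}\label{eq-g}
g=h/v+(1+n\alpha)(s_1-s)\qquad\text{satisfies}\qquad\cL g=0 .
\end{equation}
Since $\log v+\alpha\log\det r$ is concave in $h$, any other solution $h'$ with the same constant $c$ satisfies
\begin{equation}\label{eq-super}
\cL\big((h-h')/v\big)\le0 .
\end{equation}

The next lemma is an affine invariant form of the maximum principle of Krylov and Tso \cite{Kr,Ts2}. Its constant does not depend on the shape of the solution.

\begin{lemma}\label{lem-abp}
Assume $0\in\Int Q_{s_0}$ and put $Q^*=Q_{s_0}\cap(-Q_{s_0})$. Let $H$ be $S^n$ or a closed hemisphere. Let $F$ be a function on $H\times[s_0,s_1]$ with $F\ge0$ at $s=s_1$ and on $\p H$. Assume that $vF$ is smooth, or is a smooth function minus $|\nu''|\phi(\theta,s)$ with $\phi$ smooth and positive. If $\eta>0$ and $F<-2\eta g$ at some point, then
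\[
\eta^N|Q^*|\le C(n,\alpha)\int_{\{F\le-\eta g/2\}}(\cL F)_+^N\,d\mu,\qquad d\mu=v\det r\,d\sigma ds .
\]
\end{lemma}

\begin{proof}
Let $Z=v(F+\eta g)$ and $\xi\in\frac\eta2Q^*$, so that $|\xi\cdot\nu|\le\frac\eta2vg$. Then $Z-\xi\cdot\nu$ is positive at $s=s_1$ and on $\p H$, and negative somewhere. At the largest $s$ at which it vanishes, it has an interior minimum in $\nu$. In the second case $\nu''\ne0$ at this point, because $Z$ has a concave kink along $\{\nu''=0\}$. At this point
\[
\xi=\nabla Z+Z\nu,\qquad r[Z]\ge0,\qquad\p_sZ\ge0,\qquad F\le-\eta g/2 .
\]
The Jacobian of $(\nu,s)\mapsto\nabla Z+Z\nu$ is $\p_sZ\det r[Z]$. By the arithmetic-geometric mean inequality and \eqref{eq-g}, it is at most $\alpha^{-n}(\cL F/N)^Nv\det r$ at such points. The area formula concludes the proof.
\end{proof}

\section{Convergence of compact solution to a cylinder}\label{sec-asymp}

In this section $Q_s$ is a compact ancient solution. Given $m$ and a bounded convex domain $\Omega\subset\R^k$, define
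\begin{equation}\label{eq-R}
\begin{gathered}
\beta=\frac1{1+(m-1)\alpha},\qquad\Lambda_m=\frac1{|S^{m-1}|}\int_{S^n}|\nu''|^{1-p}d\sigma,\\
R(s)=\Big(\frac s\beta\Big(\frac{\Lambda_m}{|\Omega|}\Big)^\alpha\Big)^\beta .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm-asymp}
After a rotation, $Q_s$ has an asymptotic cylinder $\Omega\times\R^m$. Place the origin at any point of this cylinder and let $P_s$ be the projection of $Q_s$ to $\R^m$. There is $\gamma>0$ such that, for all large $s$,
\begin{equation}\label{eq-product}
(1-s^{-\gamma})(\bar\Omega\times P_s)\subset Q_s\subset\bar\Omega\times P_s .
\end{equation}
Moreover, $P_s/R(s)$ converges to the unit ball of $\R^m$ as $s\to\infty$.
\end{theorem}

The proof requires some preparation. For now we place the origin in $\bigcap_sQ_s$. By concavity, $Q_s\subset Q_{\lambda s}\subset\lambda Q_s$ for $\lambda\ge1$. The last bound in Lemma \ref{lem-volume}(iii) shows that $\int h\,d\sigma\approx\cD(s)$ grows by a definite factor when $s$ doubles. Therefore
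\begin{equation}\label{eq-growth}
c\lambda^c\cD(s)\le\cD(\lambda s)\le\lambda\cD(s),\qquad\lambda\ge1 .
\end{equation}

A {\em blow-down} is a family $L_s=\lim_jO_jQ_{s_js}/\cD(s_j)$, $s>0$, where $s_j\to\infty$ and $O_j\in O(N)$. Every sequence has a subsequence along which the limit exists. Let $m\ge1$ be the smallest dimension of a blow-down, and let $\cF$ be the set of blow-downs contained in $\{0\}\times\R^m=\R^m$. By a diagonal argument $\cF$ is compact. It is invariant under the rescalings $L\mapsto L^\lambda$, where $L^\lambda_s=L_{\lambda s}/\diam L_\lambda$. By \eqref{eq-growth}, $\diam L_s$ tends to $0$ as $s\to0$ and to $\infty$ as $s\to\infty$.

To retain the short directions, we rescale them separately. Given $L\in\cF$, we may adjust $O_j$ so that the $m$ longest axes of the John ellipsoid of $O_jQ_{s_j}/\cD(s_j)$ are parallel to $\R^m$. From now on we suppress $O_j$. Let $A_j(x',x'')=(B_jx',x'')$, where $B_j$ is positive definite and stretches the other $k$ semi-axes to unit length. Then $\|B_j^{-1}\|\to0$. Along a subsequence, $A_jQ_{s_js}/\cD(s_j)$ converges to bodies $\tilde Q_s$ which project onto $L_s$, and $\tilde Q_1\subset\{|x'|\le2N\}$. Let $\tilde\cU$ be the closure of $\bigcup_s\tilde Q_s$.

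\begin{lemma}\label{lem-lift}
We have $\tilde Q_s=\tilde\cU\cap(\R^k\times L_s)$. If $\R_+e\subset\bigcup_sL_s$, then $\tilde\cU$ has a recession direction of the form $\tilde e=(e',e)$.
\end{lemma}

\begin{proof}
Let $U_j(x)=U(\cD(s_j)x)/s_j$ and $\tilde U_j=U_j\circ A_j^{-1}$. The convex functions $\tilde U_j$ converge in $\Int\tilde\cU$ to a function $\tilde U$ with $\{\tilde U<s\}=\Int\tilde Q_s$, and their gradients converge almost everywhere. Fix $S$ and $\delta$. By Lemma \ref{lem-volume}(ii), $|D'U_j|\le\delta^{-1}|D''U_j|$ outside a subset of $\{U_j\le S\}$ of relative volume $C\delta^{\gamma_0}$. At the corresponding points, $|D'\tilde U_j|\le\delta^{-1}\|B_j^{-1}\||D''\tilde U_j|$. Hence $D'\tilde U=0$, and $\tilde U$ depends only on $x''$. The two sets in the first assertion are thus closed convex sets with the same interior.

Next, take $x_i\in\tilde\cU$ with $x_i''=ie$. The points $x_i/i$ lie in the fiber of $\tilde\cU$ over $e$, which is compact. Any limit point is a recession direction.
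\end{proof}

\begin{prop}\label{prop-center}
For every $L\in\cF$, the origin is an interior point of $L_1\subset\R^m$.
\end{prop}

\begin{proof}
Suppose not. The elements of $\cF$ with $0\in\p L_1$ form a compact set, and the solid angle of the cone generated by $L_1$ is lower semicontinuous. Let $\cT\neq\R^m$ be such a closed cone of least angle, and let $\cF_0=\{L\in\cF:L_1\subset\cT\}$. This set is compact and invariant under rescaling, and each of its elements generates $\cT$. If $L\in\cF_0$, a limit of $L^\lambda$ as $\lambda\to\infty$ belongs to $\cF_0$ and lies in the recession cone of the closure of $\bigcup_sL_s$. Hence this closure is $\cT$.

There is a unit vector $e\in\Int\cT$ with $x\cdot e\ge0$ on $\cT$. Otherwise, a non-zero vector separating $\Int\cT$ from the dual cone would belong to the dual cone and be non-positive on it. Let $H=\{\theta\in S^{m-1}:\theta\cdot e\ge0\}$. For $\theta\in H$, the concave function $s\mapsto h_{L_s}(\theta)$ is unbounded. By compactness, there is $c_0>0$ with
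\[
h_{L_3}-h_{L_2}\ge c_0\quad\text{on }H,\qquad\text{for all }L\in\cF_0 .
\]
For $a>0$ let $\mathsf Rx=x+2(a-x\cdot e)e$, and set
\[
\e(L,a,s)=\max_H\,(h_{\mathsf RL_s}-h_{L_s})_+\le2a .
\]
We claim that there is a bounded function $\omega(a)$, with $\omega(0+)=0$, such that for all $L\in\cF_0$
\begin{equation}\label{eq-reflect}
\e(L,a,1)\le\omega(a)\,\e(L,a,2)\qquad\text{whenever }\e(L,a,2)\le c_0 .
\end{equation}
Granting this, fix $L\in\cF_0$ and apply it to the rescalings of $L$. We get $\e(L,1,s)\le\frac12\e(L,1,2s)$ for large $s$. Since $\e(L,1,s)\le2$, it vanishes for large $s$, and then for all $s$ by \eqref{eq-reflect}. At $\theta=e$ and $s=1$ this says $2\le h_{L_1}(e)$, which contradicts $\diam L_1=1$.

\smallskip
To prove \eqref{eq-reflect}, let $\tau=\e(L,a,2)/c_0\le1$. By concavity $h_{\mathsf RL_2}\le h_{L_{2+\tau}}$ on $H$, that is, $\mathsf RL_2\subset L_{2+\tau}-\R_+e$. Take $\tilde e$ from Lemma \ref{lem-lift} and let $\tilde{\mathsf R}x=x+2(a-x''\cdot e)\tilde e$. Then
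\begin{equation}\label{eq-lifted}
\tilde{\mathsf R}\tilde Q_2\subset\tilde Q_{2+\tau}-\R_+\tilde e .
\end{equation}
Indeed, let $x\in\tilde Q_2$. If $x''\cdot e\ge a$, then $\tilde{\mathsf R}x\in x-\R_+\tilde e$. Otherwise the ray $\tilde{\mathsf R}x+\R_+\tilde e$ lies in $\tilde\cU$ and its projection meets $L_{2+\tau}$, so Lemma \ref{lem-lift} applies.

Let $Q^j_s$ be smooth approximations with $A_jQ^j_s\to\tilde Q_s$. Put $e_j=A_j^{-1}\tilde e$, and let $\mathsf R_j$ be the Euclidean reflection in $\{x\cdot e_j=a\}$. Then $e_j\to(0,e)$ and $A_j\mathsf R_jA_j^{-1}\to\tilde{\mathsf R}$. Let $h_j$ and $h_j'$ be the support functions of $Q^j_s$ and $\mathsf R_jQ^j_s$, both measured from the centroid of $Q^j_1$. They agree on the boundary of $H_j=\{\nu\cdot e_j\ge0\}$. By \eqref{eq-lifted} and \eqref{eq-approx}, there are $\delta_j\downarrow0$ such that on $H_j$
\[
h_j'(\cdot,2)\le(1+o(1))\,h_j(\cdot,2+\tau)\le(1+\delta_j)h_j(\cdot,2)+2\tau v_j(\cdot,2).
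\]
Thus Lemma \ref{lem-abp} applies on $H_j\times[1,2]$ to
\[
F_j=(h_j-h_j')/v_j+2\tau(s-1)+\delta_jg_j .
\]
We have $\cL F_j\le2\tau$ by \eqref{eq-super}, and $|Q^*|\approx c_j$ by the choice of the centroid. Also $\{F_j<0\}\subset E_j:=\{h_j<h'_j\}$.

Let $(\nu,s)\in E_j$, and let $x\in\p Q^j_s$ be the point whose normal is the reflection of $\nu$. Then $\mathsf R_jx\cdot\nu>x\cdot\nu$, which forces $x\cdot e_j<a$. These points fill a volume at most $(Ca+o(1))c_j$, because $\tilde Q_2\subset\{x''\cdot e\ge0\}$ has width at least $c$ in the direction $e$. Reflection of normals preserves $d\sigma ds$. By the uniform absolute continuity following \eqref{eq-ui}, we obtain $\limsup\mu_j(E_j)/c_j\le\omega_0(a)$, where $\omega_0$ is bounded, independent of $L$, and $\omega_0(0+)=0$.

Lemma \ref{lem-abp} now gives $F_j\ge-2\eta g_j$ for large $j$, for any $\eta>C\tau\omega_0(a)^{1/N}$. At $s=1$ this reads $h'_j-h_j\le C(2\eta+\delta_j)$ on $H_j$. Letting $j\to\infty$ proves \eqref{eq-reflect}.
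\end{proof}

\begin{prop}\label{prop-round}
If $L\in\cF$, then $L_s$ is the ball of radius $\frac12s^\beta$ about the origin. Moreover $\tilde\cU=\tilde\Omega+\tilde E$, where $\tilde\Omega\subset\{|x'|\le2N\}$ is a body in $\R^k$ and $\tilde E$ is the graph of a linear map $\R^m\to\R^k$.
\end{prop}

\begin{proof}
By Proposition \ref{prop-center} and compactness, $L_s$ contains the ball of radius $c\diam L_s$ about the origin. So $\bigcup_sL_s=\R^m$. By Lemma \ref{lem-lift}, the recession cone of $\tilde\cU$ projects onto $\R^m$ and meets $\R^k$ only at $0$. It is therefore a linear graph $\tilde E$, and the second assertion follows.

Let $h(\theta,s)$ be the support function of $L_s$ and $v=\p_sh>0$. For smooth approximations, the map sending a point to its normal and its time pushes the volume forward to $c_jv_j^{1-p}d\sigma ds$. By \eqref{eq-approx}, $v_j\to|\nu''|v(\theta,s)$ almost everywhere, and $v_j^{1-p}$ is uniformly integrable by \eqref{eq-ui}. We pass to the limit after applying $A_j$, using that all fibers of $\tilde\cU$ have the same volume. It follows that $x''\mapsto(D\tilde U/|D\tilde U|,\tilde U)$ pushes the Lebesgue measure of $\R^m$ forward to $c\,v^{1-p}d\theta ds$, for some $c>0$.

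By convexity, $1/|D\tilde U|$ is a supergradient of $h(\theta,\cdot)$ at the image point, so it equals $v$ almost everywhere. The coarea formula now identifies the surface area measure of $L_s$:
\begin{equation}\label{eq-limit}
dS(L_s)=c\,v^{-p}d\theta\qquad\text{for a.e. }s .
\end{equation}
If $m=1$, then $v$ is constant and we are done.

For $m\ge2$ we use the entropy of \cite{Fi,GN,AGN},
\begin{equation}\label{eq-entropy}
\mathcal E(s)=\frac1{1-p}\log\Big(\frac1{|S^{m-1}|}\int h^{1-p}d\theta\Big)-\frac1m\log|L_s| .
\end{equation}
For $p=1$ the first term is the mean of $\log h$. Let $q=v/h$, and let $\langle\cdot\rangle$ denote the mean with respect to $h^{1-p}d\theta$. By \eqref{eq-limit}, $m|L_s|=c\int hv^{-p}$ and $\p_s|L_s|=c\int v^{1-p}$. Hence
\[
\mathcal E'=\langle q\rangle-\langle q^{1-p}\rangle/\langle q^{-p}\rangle\ge0
\]
by Chebyshev's correlation inequality, with equality only if $q$ is independent of $\theta$.

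If $\mathcal E$ is constant, then $dS(L_s)=c(s)h^{-p}d\theta$ for a.e.\ $s$, with $h$ positive and Lipschitz. A body whose surface area measure has a positive H\"older density is $C^2$ with positive curvature \cite{Ca}, and then $L_s$ is smooth by Schauder theory. A smooth body in $\R^m$ with $K^\alpha=c\,h$ and $\alpha>\frac1{m+1}$ is a ball about the origin \cite{An03,BCD}. So $L$ consists of such balls.

In general, $\mathcal E$ is monotone and bounded. Limits of $L^\lambda$ as $\lambda\to0$ and as $\lambda\to\infty$ belong to $\cF$ and have constant entropy, so they are balls. Thus $\mathcal E(0+)=\mathcal E(\infty)$, and $\mathcal E$ is constant. Finally, \eqref{eq-limit} and $\diam L_1=1$ determine the radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-asymp}]
If $m=N$, every blow-down is the ball of Proposition \ref{prop-round}, and only the last paragraph of the proof is needed. Assume $m<N$.

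Let $w(s)$ be the least $w$ such that $Q_s$ lies within distance $w$ of an $m$-dimensional subspace $E(s)$. By the choice of $m$, $\liminf_{s\to\infty}w/\cD=0$. Any sequence $s_j\to\infty$ with $w(s_j)/\cD(s_j)\to0$ produces elements of $\cF$, and $\|B_j^{-1}\|\le w(s_j)/\cD(s_j)$. So Proposition \ref{prop-round} gives, for every $M>1$,
\begin{equation}\label{eq-w}
\cD(Ms_j)/\cD(s_j)\to M^\beta,\qquad\limsup_jw(Ms_j)/w(s_j)\le2N .
\end{equation}
Fix a large $M$. Once $s$ is large and $w/\cD$ is small, \eqref{eq-w} shows that $w/\cD$ is at least halved from $s$ to $Ms$. Hence $w/\cD\to0$, and \eqref{eq-w} holds along all sequences and for all $M$. Consequently $\cD(s)=s^{\beta+o(1)}$ and $w(s)\le s^{o(1)}$.

The set $Q_s/\cD(s)$ approaches the ball of radius $\frac12$ in $E(s)$. As the bodies are nested, the angle between $E(s)$ and $E(s')$ is at most $s^{-\beta+o(1)}$ for $s\le s'\le2s$. Thus $E(s)$ converges at this rate to a subspace, which we take to be $\R^m$. It follows that $|x'|\le s^{o(1)}$ on $Q_s$, and that $\cU=\Omega\times\R^m$ for some open convex set $\Omega$.

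Now move the origin to any point of $\cU$. For large $S$, the body $Q_S$ contains a fixed ball about the origin, and a point over each $x''$ with $|x''|\le\cD(S)/4$. By convexity it contains $S^{-o(1)}(B_1^k\times B^m_{\cD(S)})$. Lemma \ref{lem-thin} therefore gives $\gamma_2\in(0,1)$ such that, for large $S$,
\begin{equation}\label{eq-flat}
|U(x)-U(y)|\le S^{1-\gamma_2}\quad\text{for }x,y\in(1-S^{-\gamma_2})Q_S\text{ with }x''=y''.
\end{equation}
Let $\Omega_S=\{x':(x',0)\in Q_S\}$. Taking $y=0$, we get $(1-S^{-\gamma_2})\Omega_S\subset\Omega_{S/2}$. Multiplying over dyadic scales shows that $\Omega$ is bounded and that $(1-CS^{-\gamma_2})\bar\Omega\subset\Omega_S$.

Next let $s=S^{1-\gamma_2/2}$, $\eta=S^{-\beta\gamma_2/4}$ and $x\in\bar\Omega\times P_s$. The gauge function of $Q_S$ is at most $1+CS^{-\gamma_2}$ at $(x',0)$, and at most $S^{-\beta\gamma_2/2+o(1)}=o(\eta)$ at $(0,x'')$. Hence $(1-\eta)x\in(1-S^{-\gamma_2})Q_S$. The same holds for a point $y\in Q_s$ with $y''=x''$. By \eqref{eq-flat} and concavity,
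\[
(1-\eta)x\in Q_{(1+\eta)s}\subset(1+2\eta)Q_s .
\]
This proves \eqref{eq-product}.

It remains to find the radius $\rho_j=\cD(s_j)/2$ along any $s_j\to\infty$. Smooth approximations of $\rho_j^{-1}Q_{s_js}$ satisfy $h_j\to s^\beta|\nu''|$ and $v_j\to\beta s^{\beta-1}|\nu''|$. Compute $|Q^j_2|-|Q^j_1|$ once by \eqref{eq-product} and once as $c_j\int_1^2\!\int v_j^{1-p}$, using \eqref{eq-ui}. Since $(\beta-1)(1-p)+1=m\beta$, we find
\begin{equation}\label{eq-cj}
c_j\rho_j^k\to\beta^p|\Omega|/\Lambda_m .
\end{equation}
By \eqref{eq-approx} and \eqref{eq-R}, this says $\rho_j/R(s_j)\to1$.
\end{proof}

\section{Uniqueness of non-compact ancient solution}\label{sec-noncompact}

By symmetry, the center of a solid cylinder survives until extinction. Lemma \ref{lem-volume}(i) therefore has the following consequence. If $Q$ contains the $\delta$-neighborhood of a segment of length $\ell\ge\delta$ with midpoint $x$, then
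\begin{equation}\label{eq-segment}
t_Q(x)\ge c\,\ell\,\delta^{n\alpha}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-noncompact}]
The recession cone $\mathcal C$ of $\hat\Sigma_t$ is independent of $t$, because $\Phi_t$ preserves inclusions and commutes with translations. If $\mathcal C$ contains a line, the solution is stationary by \eqref{eq-segment}.

Otherwise, there is a unit vector $e\in\mathcal C$ in the interior of the dual cone; it is found as in the proof of Proposition \ref{prop-center}. We take $e=e_N$. By \eqref{eq-segment}, the solution extends to all $t\in\R$, and the projection $\Omega\subset\R^n$ of $\Int\hat\Sigma_t$ along $e_N$ is independent of $t$. Thus $\hat\Sigma_t$ is the closed epigraph of a function $u(\cdot,t)$ with bounded sublevel sets, and $u$ is convex on $\Omega\times\R$. By convexity, the limits $\lambda_\pm=\lim_{t\to\pm\infty}u_t(x,t)$ do not depend on $x$, and $0\le\lambda_-\le\lambda_+\le\infty$.

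Exhaust $\hat\Sigma_{t_0}$ by smooth bodies. Let $v_j$ be the speeds of their flows and $u_j$ the lower graph functions. Then
\begin{equation}\label{eq-graph}
(\p_tu_j)^p=\frac{\det D^2u_j}{(1+|Du_j|^2)^{(n+2-p)/2}},
\end{equation}
and so
\[
\int(\p_tu_j)^pdx=\Lambda_1,\qquad\int_{\nu_N<0}|\nu_N|v_j^{-p}d\sigma\le|\Omega| .
\]
The time derivatives converge almost everywhere by Theorem \ref{thm-harnack}. By Fatou's lemma, both integrals satisfy the same upper bounds for the limit solution, for a.e.\ $t$.

The solution is not stationary. Indeed, for $t_0\le t\le t_0+1$ and large $j$, the normals in a small neighborhood $E$ of $-e_N$ are attained in a fixed bounded set. So $\int_Ev_j^{-p}\le C$, and hence $\int_Ev_j\ge c$. Therefore $\lambda_+>0$. Letting $t\to\infty$ in the first bound gives $\lambda_+^p|\Omega|\le\Lambda_1$. In particular, $\Omega$ is bounded.

Since $\Omega$ is bounded, the supporting planes of $u$ at very negative times show that $\limsup_{t\to-\infty}h(\nu,t)/|t|\le\lambda_-|\nu_N|$ for $\nu_N<0$. As $h$ is concave in $t$, we get $\lim_{t\to-\infty}v(\nu,t)\le\lambda_-|\nu_N|$. The second bound then gives $\Lambda_1\le\lambda_-^p|\Omega|$.

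Hence $\lambda_-=\lambda_+=:\lambda$ and $u=u_0(x)+\lambda t$. By \eqref{eq-graph} and the weak continuity of Monge--Amp\`ere measures, $u_0$ solves the equation in \eqref{eq-soliton}. Since $\lambda^p|\Omega|=\Lambda_1$, its gradient image has full measure. Thus $u_0=u_\Omega+C$.
\end{proof}

\begin{remark}\label{rem-classical}
A classical solution $\hat\Sigma_t$, $0\le t\le T$, is a weak solution. The maximum principle gives $\Phi_t(\hat\Sigma_0)\subset\hat\Sigma_t$. In the compact case it also gives the reverse inclusion, by comparison with dilated bodies.

In the non-compact case, place the origin in $\Int\Phi_T(\hat\Sigma_0)$ and fix $\lambda<1$. By \eqref{eq-segment}, applied to radial segments, $\lambda\hat\Sigma_0\cap\p B_\rho\subset\Int\Phi_T(\hat\Sigma_0)$ for all large $\rho$. So there is a smooth body $Q\subset\hat\Sigma_0$ with $\lambda\hat\Sigma_0\cap\bar B_\rho\subset\Int Q$ and $\lambda\hat\Sigma_0\cap\p B_\rho\subset\Int\Phi_T(Q)$. The maximum principle in $B_\rho$ gives $\lambda\hat\Sigma_{t/\lambda^{1+n\alpha}}\cap B_\rho\subset\Phi_t(Q)$. Now let $\rho\to\infty$ and $\lambda\to1$.
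\end{remark}

\section{Existence of compact ancient solution}\label{sec-existence}

\begin{proof}[Proof of Theorem \ref{thm-existence}]
For $m=N$ we take the sphere. Let $m<N$ and assume $0\in\Omega$. Let $Q^j_s$, $0<s\le T_j$, be the flow of $\bar\Omega\times\bar B^m_j$, parametrized by the remaining lifetime. Then $T_j\to\infty$ by Lemma \ref{lem-volume}(i). Each $Q^j_s$ is $O(m)$-invariant, so its projection to $\R^k$ is its central slice $\Omega^j_s$.

Suppose that $\Omega^j_s\supset\frac12\Omega$, and let $\rho=\max_{Q^j_s}|x''|$. By convexity,
\[
c(B_1^k\times B^m_\rho)\subset Q^j_s\subset C(B_1^k\times B_\rho^m),
\]
with constants depending on $\Omega$. Lemma \ref{lem-volume}(i) gives $\rho^m\approx s^p(1+\rho)^{1-p}$. Hence $\rho\approx s^\beta$ if $s$ is large.

By Lemma \ref{lem-thin}, with $\eta=\rho^{-\gamma_1}$, the arrival time of $Q^j_s$ oscillates by at most $\eta s$ on $(1-\eta)\Omega^j_s\times\{0\}$. By symmetry, it attains its maximum $s$ at a point $x_*$ of the central slice. By Theorem \ref{thm-harnack}, its value at $(1-\eta)x_*$ is at least $(1-\eta)^{1+n\alpha}s$. So it exceeds $s/2$ on all of $(1-\eta)\Omega^j_s\times\{0\}$, and
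\[
\Omega^j_{s/2}\supset(1-Cs^{-\beta\gamma_1})\,\Omega^j_s .
\]

We iterate, starting from $s=T_j$. The losses are summable over dyadic scales. Hence there are $s_0$ and $C$, independent of $j$, such that
\[
\Omega^j_s\supset(1-Cs^{-\beta\gamma_1})\Omega\supset\tfrac12\Omega\qquad\text{and}\qquad\rho\approx s^\beta\qquad\text{for }s_0\le s\le T_j .
\]
By the continuity of $\Phi_t$, a subsequence converges to an $O(m)$-invariant ancient solution $Q_s$. It lies in $\bar\Omega\times\R^m$, and the closure of $\bigcup_sQ_s$ contains $\Omega\times\{0\}$ and $\{0\}\times\R^m$. By convexity it sweeps out $\Omega\times\R^m$. We set $\Gamma^\Omega_t=\p Q_{-t}$.
\end{proof}

\section{Uniqueness of compact ancient solution}\label{sec-unique}

By Theorem \ref{thm-asymp}, it suffices to compare the solution $Q_s$ of Section \ref{sec-existence} with an arbitrary compact ancient solution $Q'_s$ having the same asymptotic cylinder $\Omega\times\R^m$. Assume $0\in\Omega$, and let $\gamma$ be an exponent for which \eqref{eq-product} holds for both solutions. Their support functions $h,h'$ are comparable to $h_*=|\nu'|+R(s)|\nu''|$. We measure their distance modulo translations by
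\[
d(s)=\inf_{\tau>-s,\ \xi\in\R^m}\ \max_{\nu\in S^n}\frac{|h'(\nu,s)-h(\nu,s+\tau)-\xi\cdot\nu''|}{h_*(\nu,s)} .
\]
By Theorem \ref{thm-asymp}, $d(s)\to0$ as $s\to\infty$. For large $s$ the infimum is attained, with $\tau=o(s)$ and $\xi=o(R(s))$.

We first outline the argument. As in \cite{WZ}, the aim is to show that two different solutions would separate too fast as $s\to\infty$. Their difference has two parts. One comes from the cross-sections. It has relative size at most $s^{-\gamma}$, and it is controlled by the function $g$ of \eqref{eq-g}, which generates dilations. The other is a displacement of the rim. We show that this is asymptotically a function of $(\theta,s)$ alone, and that it solves a heat equation on $S^{m-1}$ whose source is bounded by the first part. The harmonics of degree $0$ and $1$ correspond to translations. The others decay under the flow, at the relative rate
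\[
\kappa=2m\alpha\beta-1=\beta\big((m+1)\alpha-1\big)>0 .
\]
This leads to the following estimate. It is essential that $C_0$ does not depend on $M$.

\begin{prop}\label{prop-key}
There is $C_0$ such that, for every $M\ge2$ and all sufficiently large $s$,
\[
d(s)\le C_0\min\{d(Ms),s^{-\gamma}\}+C_0M^{-\kappa}d(Ms).
\]
\end{prop}

\begin{proof}
Fix $M$ and a sequence $s_j\to\infty$, and put $\e_j=d(Ms_j)$. If $\e_j=0$, then $d(s_j)=0$ by forward uniqueness, so we assume $\e_j>0$. Passing to a subsequence, $\lambda_j:=\min\{1,s_j^{-\gamma}/\e_j\}\to\lambda$. It suffices to show that, along a further subsequence,
\begin{equation}\label{eq-goal}
d(s_j)\le C(\lambda+M^{-\kappa})\e_j .
\end{equation}
Constants $C$ and $C_1$ are independent of $M$, while $C_M$ may depend on it. Convergence in measure refers to $d\sigma ds$ on $S^n\times[1,M]$.

\smallskip
\noindent{\em Step 1: two non-negative supersolutions.}
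Replace $Q$ by the translate which realizes $d(Ms_j)$, and rescale both solutions with $\rho_j=R(s_j)$. Let $h_j,h_j'$ be smooth approximations with relative error $o(\e_j)$ and $o(s_j^{-\gamma})$, the first one rotationally symmetric. By Theorem \ref{thm-asymp} and \eqref{eq-approx},
\begin{equation}\label{eq-model}
h_j=(1+o(1))\big(h_\Omega(\nu')/\rho_j+s^\beta|\nu''|\big),\qquad v_j=\beta s^{\beta-1}|\nu''|+o(h_j),
\end{equation}
uniformly on $S^n\times[\frac12,2M]$. The same holds for $h_j'$ and $v_j'$.

We claim that at $s=M$
\begin{equation}\label{eq-initial}
|h_j-h_j'|\le C_1\e_j(\lambda_jh_j+Mv_j),
\end{equation}
and likewise with $h_j',v_j'$ on the right. This is clear if $\lambda_j=1$. Otherwise $\lambda_j\e_j=s_j^{-\gamma}$. By \eqref{eq-product}, each of the two support functions equals $h_\Omega(\nu')/\rho_j$ plus its value at $(0,\nu'')$, up to an error $Cs_j^{-\gamma}h_j$. Hence
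\[
|h_j-h_j'|\le Cs_j^{-\gamma}h_j+C\e_jM^\beta|\nu''| .
\]
The same splitting, with \eqref{eq-approx} and with \eqref{eq-model} at $(0,\theta)$, gives
\[
2\e_jMv_j(\nu,M)\ge h_j(\nu,M+\e_jM)-h_j(\nu,M)\ge\tfrac\beta2\e_jM^\beta|\nu''|-Cs_j^{-\gamma}h_j .
\]
These two inequalities prove the claim.

Let $\cL$ and $g_j$ be given by \eqref{eq-L} and \eqref{eq-g} for $h_j$ on $[1,M]$, and define
\[
F_j=C_1M+C_1\lambda_jg_j+\frac{h_j-h_j'}{\e_jv_j}.
\]
Then $\cL F_j\le0$ by \eqref{eq-super}, so $F_j\ge0$ by \eqref{eq-initial} and the maximum principle. Define $F_j'\ge0$ in the same way, with the roles of the solutions exchanged.

On compact subsets of $\{\nu''\ne0\}$ we have $v_j'/v_j\to1$ and $h_j/v_j\to s/\beta$. Thus the inequalities $F_j,F_j'\ge0$ bound $(h_j-h'_j)/(\e_jv_j)$ from both sides. On each such set, $F_j,F_j'\le C_M$ for large $j$, and
\begin{equation}\label{eq-sum}
F_j+F_j'\to2C_1M+2C_1\lambda\big(s/\beta+(1+n\alpha)(M-s)\big)=:A-Bs .
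\end{equation}
Here $0\le A\le CM$ and $B=2C_1k\alpha\lambda$.

\smallskip
\noindent{\em Step 2: $F_j$ depends only on $(\theta,s)$ in the limit.}
We have $\cL e^{-F_j}\ge\alpha e^{-F_j}v_j\,r_j^{-1}(\nabla F_j,\nabla F_j)$. Multiply by $v_j^{1-p}$ and integrate, using the divergence form in \eqref{eq-L}:
\[
\alpha\int_1^M\!\!\int e^{-F_j}v_j^{2-p}r_j^{-1}(\nabla F_j,\nabla F_j)\le\int v_j^{1-p}\Big|_{s=M}+\int_1^M\!\!\int|\p_sv_j^{1-p}|\le C_M .
\]
The last inequality follows from \eqref{eq-ui}, since $e^{-s}v_j$ is monotone in $s$.

Write $\nu=(z,\theta)/\sqrt{1+|z|^2}$ with $z\in\R^k$. For a smooth vector field $X$ and $Z\ge1$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_1^M\!\!\int_{|z|\le Z}|XF_j|\Big)^2\le C_{M,Z}\int_1^M\!\!\int_{|z|\le Z}r_j(X,X).
\]
As $h_j\to s^\beta|\nu''|$, the non-negative forms $r_j$ converge weakly to $s^\beta r[|\nu''|]$. This form vanishes on the vectors $\p/\p z_i$. So $\p_zF_j\to0$ in $L^1_{loc}$, while $\nabla_\theta F_j$ is bounded in $L^1_{loc}$.

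Let $\Theta_j(\theta,s)$ be the mean of $F_j$ over $|z|\le1$; if $k=0$, then $\Theta_j=F_j$. By the Poincar\'e inequality in $z$,
\begin{equation}\label{eq-mix}
F_j-\Theta_j\to0\text{ in measure},\qquad0\le\Theta_j\le C_M,\qquad\|\nabla\Theta_j\|_{L^1}\le C_M .
\end{equation}
Define $\Theta_j'$ similarly. Along a subsequence, $\Theta_j\to\Theta$ and $\Theta_j'\to\Theta'$ weakly-$*$ in $L^\infty$. By \eqref{eq-sum}, $\Theta+\Theta'=A-Bs$.

\smallskip
\noindent{\em Step 3: the operator on functions of $\theta$.}
We claim that, uniformly for $\phi$ in bounded subsets of $C^2(S^{m-1})$,
\begin{equation}\label{eq-trace}
\tr\big(r_j^{-1}r[|\nu''|\phi]\big)-s^{-\beta}\big(\Delta\phi+(m-1)\phi\big)\to0\quad\text{in measure},
\end{equation}
and that the same holds for $r_j'$.

The matrix $r[|\nu''|\phi]$ equals $|\nu''|^{-1}(\nabla^2\phi+\phi I)$ on the space $\{(0,Y):Y\perp\theta\}$, and vanishes on its orthogonal complement. By rotational symmetry, this space is an eigenspace of $r_j$. The eigenvalue is $|\nu''|^{-1}$ times the distance from the axis of the point with normal $\nu$, and this distance tends to $s^\beta$. This proves \eqref{eq-trace} for $r_j$.

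For $r'_j$ it suffices to show that the eigenvalues of $Y_j=(r_j')^{-1}r_j$ tend to $1$ in measure, since $r[|\nu''|\phi]$ is a difference of two non-negative forms of the same type. Fix $s$. The integrals $\int|\nu''|\tr Y_j\det r_j'\,d\sigma$ and $\int|\nu''|\det r_j'\,d\sigma$ are multiples of mixed volumes involving the ball $B^m_1$. Mixed volumes are monotone \cite[Section 5.1]{Sc}. So \eqref{eq-model} and \eqref{eq-cj} give
\[
\limsup_j\int|\nu''|(v_j')^{-p}\tr Y_j\,d\sigma\le n\,\Lambda_m|S^{m-1}|\beta^{-p}s^{\beta(m-1)} .
\]
On the other hand, $\det Y_j=(v_j'/v_j)^p\to1$ where $\nu''\ne0$, and $\beta(m-1)=(1-\beta)p$. By Fatou's lemma, the right side is at most the lower limit of $\int|\nu''|(v_j')^{-p}\,n(\det Y_j)^{1/n}d\sigma$. Hence the non-negative function $\tr Y_j-n(\det Y_j)^{1/n}$ tends to zero in measure, and the claim follows.

\smallskip
\noindent{\em Step 4: a lower barrier.}
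Let $\cH=\p_s+\frac{\alpha\beta}s\Delta$ on $S^{m-1}\times[1,M]$. For bounded $f$, the continuous function
\[
\mathcal Pf(s)=\int_s^Me^{s-s'}e^{\alpha\beta\log(s'/s)\Delta}f(s')\,ds'
\]
solves $\cH\psi=\psi-f$ with $\psi(M)=0$. Put $\psi=\mathcal P\Theta$ and $\psi'=\mathcal P\Theta'$. We claim that, uniformly on $\{\nu''\ne0\}$,
\begin{equation}\label{eq-barrier}
F_j\ge\psi-o(1)g_j,\qquad F_j'\ge\psi'-o(1)g_j' .
\end{equation}
We prove the first inequality; by Step 3, the proof of the second is the same.

Fix $t>0$ and let $\psi_j=\mathcal P(e^{t\Delta}\Theta_j)$. Then $0\le\psi_j\le C_M$. The derivatives $\p_s\psi_j$, $\nabla\psi_j$ and $\nabla^2\psi_j$ are bounded independently of $j$, and $\psi_j\to e^{t\Delta}\psi$ uniformly. Choose $b=b(t,M)>0$ so large that $\ell_j=\beta s^{\beta-1}|\nu''|(\psi_j+b)$ is convex in $\nu$, and set $\hat\psi_j=\ell_j/v_j-b$. By \eqref{eq-model}, there are $\delta_j\to0$ with $|\hat\psi_j-\psi_j|\le\delta_jg_j$. Moreover,
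\[
\cL\hat\psi_j=\p_s\ell_j/v_j+\alpha\tr(r_j^{-1}r[\ell_j])\ge-C_{t,M}\,g_j .
\]
By \eqref{eq-trace} and the identity $1-\beta=(m-1)\alpha\beta$, we also have $\cL\hat\psi_j-\cH\psi_j\to0$ in measure.

We apply Lemma \ref{lem-abp} to $\tilde F_j=F_j-\hat\psi_j+\delta_jg_j$. Since $\tilde F_j\ge F_j-\psi_j$, it is non-negative at $s=M$. On $E_j=\{\tilde F_j\le-\eta g_j/2\}$ we have $F_j<\psi_j$ and $g_j\le C_M/\eta$. Hence $\cL\tilde F_j\le-\cL\hat\psi_j$ is bounded above on $E_j$, independently of $j$. By \eqref{eq-mix}, on $E_j$,
\[
\cL\tilde F_j\le e^{t\Delta}\Theta_j-\psi_j+o(1)\le|e^{t\Delta}\Theta_j-\Theta_j|+o(1),
\]
where $o(1)$ tends to zero in measure.

Now $\|e^{t\Delta}\Theta_j-\Theta_j\|_{L^1}\le C_M\sqrt t$ by \eqref{eq-mix}, and $v_j^{1-p}$ converges in $L^1$ to $(\beta s^{\beta-1}|\nu''|)^{1-p}$ by \eqref{eq-ui}. As $|Q^*|\approx c_j$, we obtain, for every $\eta>0$,
\[
\limsup_j\frac1{|Q^*|}\int_{E_j}(\cL\tilde F_j)_+^Nd\mu_j\le C_M\sqrt t .
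\]
Taking $\eta=C_Mt^{1/(2N)}$ with a larger constant, Lemma \ref{lem-abp} gives $F_j\ge\psi_j-2(\eta+\delta_j)g_j$ for large $j$. Since $t$ is arbitrary and $g_j\ge c$, this proves \eqref{eq-barrier}.

\smallskip
\noindent{\em Step 5: conclusion.}
Averaging \eqref{eq-barrier} over $|z|\le1$ gives $\Theta\ge\psi$ and $\Theta'\ge\psi'$. The sum of the barriers is explicit:
\[
\psi+\psi'=\mathcal P(A-Bs)=A-Bs-B-(A-BM-B)e^{s-M}.
\]
Therefore
\begin{equation}\label{eq-source}
0\le\Theta-\psi\le(\Theta-\psi)+(\Theta'-\psi')\le C(\lambda+Me^{s-M}).
\end{equation}
Let $\Pi$ be the projection onto spherical harmonics of degree at least $2$; it is zero if $m=1$. Then $\|e^{t\Delta}\Pi f\|_\infty\le Ce^{-2mt}\|f\|_\infty$. Duhamel's formula for $\cH\psi=-(\Theta-\psi)$ gives
\begin{equation}\label{eq-high}
\|\Pi\psi(\cdot,1)\|_\infty\le C\int_1^Ms^{-1-\kappa}(\lambda+Me^{s-M})\,ds\le C(\lambda+M^{-\kappa}).
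\end{equation}

Let $A_1=C_1M+C_1\lambda(1+n\alpha)(M-1)$, and put $\phi=A_1-\psi(\cdot,1)$ and $\phi'=A_1-\psi'(\cdot,1)$. Since $A-B\ge2A_1$, the formula for $\psi+\psi'$ gives $\phi+\phi'\le C(\lambda+Me^{-M})$. At $s=1$, by \eqref{eq-model}, the inequalities \eqref{eq-barrier} read
\begin{align*}
(h_j'-h_j)/\e_j&\le\beta|\nu''|\phi+(C_1\lambda+o(1))h_j,\\
(h_j-h_j')/\e_j&\le\beta|\nu''|\phi'+(C_1\lambda+o(1))h_j .
\end{align*}
Write $\phi-\Pi\phi=\tau+\xi\cdot\theta/\beta$. Combining the two inequalities with \eqref{eq-high}, we get for large $j$
\[
\big|h_j'-h_j-\e_j(\beta\tau|\nu''|+\xi\cdot\nu'')\big|\le C(\lambda+M^{-\kappa})\e_jh_j\qquad\text{at }s=1 .
\]
Finally, $h_j(\nu,1+\e_j\tau)=h_j(\nu,1)+\e_j\beta\tau|\nu''|+o(\e_j)h_j$ by \eqref{eq-model}. This proves \eqref{eq-goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-compact}]
Choose $M$ with $C_0M^{-\kappa}\le\frac12$ and $C_0+1<M^\gamma$. For large $s$, Proposition \ref{prop-key} gives $d(s)\le C_0s^{-\gamma}+\frac12d(Ms)$. Since $d$ is bounded, iteration yields $d(s)\le2C_0s^{-\gamma}$. The proposition also gives $d(s)\le(C_0+1)d(Ms)$. Hence
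\[
d(s)\le(C_0+1)^id(M^is)\le2C_0s^{-\gamma}\big((C_0+1)M^{-\gamma}\big)^i\to0\qquad\text{as }i\to\infty .
\]
So for every large $s$ we have $Q'_s=Q_{s+\tau}+\xi$, for some $\tau$ and some $\xi\in\R^m$. Comparing lifetimes shows that $\tau=0$. By forward uniqueness the identity persists for smaller $s$, so $\xi$ does not depend on $s$.
\end{proof}

\section{Ancient solutions for small powers}\label{sec-sharp}

In this section $p\ge2$. The properties of weak solutions stated before Lemma \ref{lem-volume} hold for all $\alpha>0$.

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Suppose that a compact ancient solution lies in $\bar\Omega\times\R$, and place the origin in $\bigcap_sQ_s$. By concavity, $h\le C(1+s|\nu_N|)$ for $s\ge1$. So smooth approximations satisfy $v\le C(s^{-1}+|\nu_N|)$. Cauchy's projection formula then bounds $\int|\nu_N|(s^{-1}+|\nu_N|)^{-p}d\sigma$ independently of $s$. For $p\ge2$ this integral tends to infinity as $s\to\infty$, which proves the first assertion.

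For the second, we use a limiting construction of the kind found in \cite{Wa}. If $\alpha=\frac1{n+2}$, ellipsoids shrink homothetically and there is nothing to prove. For an $O(n)\times O(1)$-invariant body $Q$, let $q(Q)$ be the ratio of its half-length along the axis to its radius. Its arrival time is maximal at the origin. By Theorem \ref{thm-harnack}, its flow therefore satisfies
\begin{equation}\label{eq-sym}
Q_s\subset Q_S\subset(1+n\alpha)(S/s)\,Q_s,\qquad s\le S .
\end{equation}
Consider such flows $Q^j_s$, $0<s\le T_j$, with $T_j\to\infty$ and $\frac12\le q(Q^j_1)\le2$. By \eqref{eq-sym}, a subsequence converges to an ancient solution.

Let $\frac1{n+2}<\alpha\le\frac12$, and start from ellipsoids with $q=j$. Their flows become round \cite{AGN,An03,BCD}. Rescale each so that the first time at which $q=2$ is $s=1$. By \eqref{eq-sym}, $T_j\ge cj$. The limit has $q(Q_1)=2$, and $q\ge2$ for $s\ge1$. Its length is unbounded, and so is its radius by the first assertion. Hence it sweeps out $\R^N$.

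Let $\alpha<\frac1{n+2}$, and start from ellipsoids with $q=1+1/j$. Suppose first that $q$ leaves $(\frac12,2)$ for infinitely many $j$. Rescale so that this first happens at $s=1$. Then $T_j\to\infty$, by continuous dependence at the ball. The limit has $q(Q_1)\ne1$, and $\frac12\le q\le2$ for $s\ge1$. So it is not a sphere and it sweeps out $\R^N$.

Otherwise, $\frac12<q<2$ along the whole flow of one of these ellipsoids $Q$. Blowing up at the extinction time gives an ancient solution which sweeps out $\R^N$. The entropy \eqref{eq-entropy}, with $m=N$, is non-increasing in $t$ by the computation in Proposition \ref{prop-round}. The mean of $h^{-N}$ for the ellipsoid is $|B_1|/|Q|$, and $p-1>N$. By Jensen's inequality, $Q$ has strictly smaller entropy than a ball. Hence the limit is not a sphere.
\end{proof}

\end{document}
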